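\documentclass[12pt,oneside]{amsart}
\usepackage{geometry}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\de}{\delta}
\newcommand{\eps}{\epsilon}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}

\title[The sharp thickness threshold for distance trees]
{Distance Trees in Products of Cantor Sets and the Sharp Thickness Threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $d(\tau)=\log 2/\log(2+1/\tau)$. We prove that if $K_1,K_2\subset\R$ are Cantor sets whose thicknesses satisfy $d(\tau(K_1))+d(\tau(K_2))>1$, then for every finite tree the set of edge length vectors realized in $K_1\times K_2$ has non-empty interior. The constant $1$ cannot be lowered. For $K\times K$ this replaces the condition $\tau(K)>1$ of McDonald and Taylor by $\tau(K)>1/2$. More generally, the conclusion holds for every compact planar set of lower dimension greater than $1$. In particular, the distance set of an Ahlfors regular planar set of dimension greater than $1$ contains an interval.
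\end{abstract}

\maketitle

\section{Introduction}

By a theorem of Steinhaus, a planar set of positive Lebesgue measure realizes every sufficiently small distance. A null set may still realize a whole interval of distances, or an open set of more complicated patterns, and one would like to know how large it must be for this to be guaranteed. We study this question for patterns modeled on trees.

\begin{defn}[Tree distance sets]
Let $T$ be a tree on the vertices $\{1,\dots,k+1\}$, $k\ge1$, with adjacency relation $\sim$. For $E\subset\R^2$, put
\[
\Delta_T(E)=\{(|x^i-x^j|)_{i\sim j}: x^1,\dots,x^{k+1}\in E\text{ distinct}\}\subset\R^k .
\]
When $T$ is a single edge we write $\Delta(E)$ and speak of the \textbf{distance set}.
\end{defn}

Let $E\subset \R^2$ be compact. Mattila and Sj\"olin \cite{MS} proved that $\Delta(E)$ has non-empty interior if $\dim_{\rm H}(E)>3/2$. This was extended to chains by Bennett, Iosevich and Taylor \cite{BIT} and to trees by Iosevich and Taylor \cite{IT}. Pinned versions hold above $7/4$ \cite{BFOP}.

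Much more is known if one asks only for positive Lebesgue measure. Dimension greater than $5/4$ suffices for distances \cite{GIOW} and for trees \cite{OT}. For distances, Liu showed that $\dim_{\rm H}(E)=\dim_{\rm P}(E)>1$ suffices (see \cite{GLW}), and a recent preprint \cite{OAI} announces Falconer's conjecture in full. These statements do not provide an interval. To our knowledge $3/2$ has remained the best threshold for interior, even for a single edge and even in the class of Ahlfors regular sets.

For product sets, another approach is available through Newhouse thickness.

\begin{defn}[Thickness]
A \textbf{Cantor set} $K\subset\R$ is a non-empty compact, perfect, totally disconnected set, and its \textbf{gaps} are the components of $\R\setminus K$. Its \textbf{thickness} $\tau(K)$ is the infimum of
\[
\frac{\operatorname{dist}(U,U')}{\min(|U|,|U'|)}
\]
over pairs of distinct gaps $U,U'$, at least one of which is bounded.
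\end{defn}

This agrees with the usual definition by bridges \cite{PT}. Building on work of Simon and Taylor \cite{ST}, McDonald and Taylor \cite{MT} proved that $\Delta_T(K_1\times K_2)$ has non-empty interior for every finite tree $T$ provided
\begin{equation}\label{newhouse}
\tau(K_1)\cdot\tau(K_2)>1 .
\end{equation}
They handled the middle thirds Cantor set by a separate argument, and later found constant gap and infinite trees in thick products \cite{MT2}. Higher dimensional versions are due to Boone and Palsson \cite{BP}. Jung and Taylor \cite{JT} allow one factor to be an arbitrary Cantor set, but the other factor is then specially constructed and has positive Lebesgue measure. Condition \eqref{newhouse} comes from the Newhouse gap lemma. We will see that it is not the true threshold for trees.

\subsection{\textit{Main results}}
For $\tau>0$ let
\[
d(\tau)=\frac{\log 2}{\log(2+1/\tau)},
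\]
the dimension of the central Cantor set of thickness $\tau$.

\begin{thm}[Sharp thickness threshold for trees]\label{main}
Let $\tau_1,\tau_2>0$.
\begin{enumerate}[(i)]
\item Suppose $d(\tau_1)+d(\tau_2)>1$. If $K_1,K_2$ are Cantor sets with $\tau(K_i)\ge\tau_i$, then $\Delta_T(K_1\times K_2)$ has non-empty interior for every finite tree $T$.
\item Suppose $d(\tau_1)+d(\tau_2)<1$. There are Cantor sets with $\tau(K_i)=\tau_i$ such that $\Delta_T(K_1\times K_2)$ is Lebesgue null for every tree $T$ with sufficiently many edges.
\end{enumerate}
\end{thm}

Since $2+u<2^{1+u}$ for $u>0$, we have $d(\tau)>\tau/(1+\tau)$. Also, $\tau_1\tau_2\ge1$ is equivalent to $\frac{\tau_1}{1+\tau_1}+\frac{\tau_2}{1+\tau_2}\ge1$. So the open region in (i) contains the whole closed region $\tau_1\tau_2\ge 1$, and with it the middle thirds Cantor set. For $K\times K$ the condition is $\tau(K)>1/2$, and $1/2$ cannot be replaced by a smaller number.

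\subsection{\textit{General planar sets}}
Neither thickness nor the product structure is essential. What matters is that the set has dimension greater than $1$ at every location and scale.

\begin{defn}[Lower dimension]
The \textbf{lower dimension} $\dim_{\rm L}(E)$ of a non-empty compact set $E$ is the supremum of those $s$ for which there is $c>0$ such that $E\cap B(x,r)$ contains a $\rho$-separated set of at least $c(r/\rho)^s$ points whenever $x\in E$ and $0<\rho\le r\le1$.
\end{defn}

\begin{thm}[Interior of tree distance sets above dimension one]\label{general}
Let $E\subset\R^2$ be compact with $\dim_{\rm L}(E)>1$. There is a non-empty open interval $I$ such that, for every finite tree $T$ and every $t\in I$, the point $(t,\dots,t)$ lies in the interior of $\Delta_T(E)$.
\end{thm}

An Ahlfors $s$-regular set has lower dimension $s$. For these sets, which include self-similar sets with the open set condition, Theorem \ref{general} lowers the threshold of \cite{MS,BIT,IT} from $3/2$ to $1$. The examples in Theorem \ref{main}(ii) are Ahlfors regular, so the new threshold is optimal for trees.

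\begin{remark}
We do not decide the critical case $d(\tau_1)+d(\tau_2)=1$. Unlike \cite{MT}, we treat only Euclidean distance, and we do not find a single pin which sees an interval of distances. Jung and Taylor \cite{JT} conjecture that pinned chain distance sets of planar sets have interior whenever $\dim_{\rm H}(E)>1$. Theorem \ref{general} is an unpinned version of this statement, with lower dimension in place of Hausdorff dimension.
\end{remark}

\subsection{\textit{Method of proof}}
The gap lemma is replaced by a continuity theorem for distance measures. Let $\cQ_j$ be the family of half-open dyadic squares of side $2^{-j}$. Write $Q_j(x)$ for the one containing $x$, and $c_j(x)$ for its center.

\begin{defn}[Decaying measures]
Let $1<s\le2$ and $C_0\ge1$. A Borel probability measure $\si$ on a dyadic square $Q_*$ is \textbf{$(s,C_0)$-decaying} if
\[
\si(Q')\le C_02^{-s(j'-j)}\si(Q)\quad\text{whenever } Q'\subset Q\subset Q_*,\ Q\in\cQ_j,\ Q'\in\cQ_{j'} .
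\]
\end{defn}

Such measures have no atoms. The property passes, with the same constants, to normalized restrictions to dyadic subsquares, and it is preserved by the homotheties between dyadic squares.

\begin{thm}[Continuity of pruned distance measures]\label{continuity}
Let $\mu,\nu$ be $(s,C_0)$-decaying measures on squares $X_0,Y_0\in\cQ_0$ with $\operatorname{dist}(X_0,Y_0)\ge1$. There is a Borel set $G\subset X_0\times Y_0$ with $(\mu\times\nu)(G)\ge1/2$ and the following properties.
\begin{enumerate}[(i)]
\item For Borel sets $X\subset X_0$ and $Y\subset Y_0$, the image of $(\mu\times\nu)|_{G\cap(X\times Y)}$ under $(x,y)\mapsto|x-y|$ has a continuous density $t\mapsto\cB_t(X,Y)$.
\item For each $\eps>0$ there is a bounded Borel function $L_t(x,y)$, Lipschitz in $t$ uniformly in $(x,y)$, such that
\[
\Big|\cB_t(X,Y)-\int_Y\int_X L_t(x,y)\,d\mu(x)\,d\nu(y)\Big|\le\eps\quad\text{for all }t,X,Y.
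\]
\end{enumerate}
\end{thm}

To obtain $G$, we discard a pair $(x,y)$ if, at too many scales, $x$ or $y$ lies in an overly heavy strip perpendicular to $x-y$. For the remaining pairs, the intersection of the set with a circle branches at most scales. This produces quadruples $x,x',y,y'$ for which
\[
|x-y'|-|x-y|-|x'-y'|+|x'-y|
\]
is a small but definite fraction of a given wavelength, and such quadruples force cancellation at that wavelength. A martingale adds up the gains from different scales. We then apply the same estimate to auxiliary measures, to show that the discarded pairs carry little mass near \emph{every} level set $|x-y|=t$.

Several of these ideas have a history. Gaining a little cancellation at each of many scales is Dolgopyat's method \cite{Dol}, and our use of it is modeled on the fractal uncertainty principle of Dyatlov and Jin \cite{DJ}. The removal of bad directions and heavy tubes by means of Orponen's radial projection theorem \cite{Orp} comes from Keleti and Shmerkin \cite{KS} and from Guth, Iosevich, Ou and Wang \cite{GIOW}; a multiscale version is due to Liu (see \cite{GLW}). That thin sets of directions can behave like typical ones, under regularity or branching hypotheses, was shown at the level of dimension by Orponen \cite{Orp2}, Orponen and Shmerkin \cite{OS}, and Cohen, Shmerkin, Wang and Zakharov \cite{CSWZ}. Of these results, only the radial projection theorem is used below.

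Section \ref{sec:mechanism} converts Theorem \ref{continuity} into a statement about trees. Section \ref{sec:contexts} deduces Theorems \ref{main} and \ref{general}, and Section \ref{sec:continuity} proves Theorem \ref{continuity}.

\section{Converting Continuity into Tree Theorems}\label{sec:mechanism}

In this section we assume Theorem \ref{continuity} and prove the following.

\begin{thm}[From measures to trees]\label{mechanism}
Let $\mu,\nu$ be as in Theorem \ref{continuity}, and let $E$ be a compact set with $\mu(E)=\nu(E)=1$. Then the conclusion of Theorem \ref{general} holds for $E$.
\end{thm}

The quantity $\cB_t(X,Y)$ is non-negative and finitely additive in each set. By Theorem \ref{continuity}(ii), for each $\eps>0$ there is $\eps'>0$ such that, for all $X,Y,t,t'$,
\begin{equation}\label{equi}
\begin{aligned}
\cB_t(X,Y)&\le\eps&&\text{if }\min(\mu(X),\nu(Y))\le\eps',\\
|\cB_t(X,Y)-\cB_{t'}(X,Y)|&\le\eps&&\text{if }|t-t'|\le\eps'.
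\end{aligned}
\end{equation}
In particular $\cB_t(\cdot,Y)$ and $\cB_t(X,\cdot)$ are measures, absolutely continuous with respect to $\mu$ and $\nu$. Moreover,
\begin{equation}\label{support}
\cB_t(X,Y)=0\quad\text{if no pair in $X\times Y$ is at distance $t$.}
\end{equation}
For compact $X,Y$ this holds because $t$ lies outside the support of the distance measure. The general case follows from inner regularity and \eqref{equi}.

Since $\int\cB_t(X_0,Y_0)\,dt\ge1/2$, there is a non-empty open interval $I$ on which $\cB_t(X_0,Y_0)>0$. The next lemma takes the place of the pin wiggling lemmas of \cite{MT}.

\begin{lem}[Pin wiggling in measure]\label{wiggle}
For each $t_0\in I$ there are Borel sets $X_*\subset X_0\cap E$ and $Y_*\subset Y_0\cap E$ of positive measure with the following property. Given $q\in\mathbb N$ and $\eps>0$, there is $\eps'>0$ such that whenever $|t-t_0|<\eps'$ and $Y\subset Y_*$ is Borel with $\nu(Y_*\setminus Y)<\eps'$, there is a Borel set $X\subset X_*$ with $\mu(X_*\setminus X)<\eps$, each point of which is at distance exactly $t$ from at least $q$ points of $Y$. The same holds with the two sides exchanged.
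\end{lem}

\begin{proof}
Write $\cB=\cB_{t_0}$ and $\beta=\cB(X_0,Y_0)$. We first delete points of small degree. Start from $X_1=X_0\cap E$ and $Y_1=Y_0\cap E$. Let $X_{i+1}$ be the part of $X_i$ where the $\mu$-density of $\cB(\cdot,Y_i)$ is at least $\beta/4$, and let $Y_{i+1}$ be the part of $Y_i$ where the $\nu$-density of $\cB(X_{i+1},\cdot)$ is at least $\beta/4$. Each deletion lowers $\cB$ by at most $\beta/4$ times the measure deleted, so $\cB(X_i,Y_i)\ge\beta/2$ for all $i$. Put $X_*=\bigcap X_i$ and $Y_*=\bigcap Y_i$. By \eqref{equi} these sets have positive measure, and
\[
\cB(X',Y_*)\ge\tfrac\beta4\mu(X'),\qquad \cB(X_*,Y')\ge\tfrac\beta4\nu(Y')
\]
for all Borel $X'\subset X_*$ and $Y'\subset Y_*$. The situation is now symmetric, so we prove only the first assertion.

Let $\eps_1=\beta\eps/(13q^2)$. Cut each set $Y_*\cap Q$, $Q\in\cQ_j$, into $q$ Borel pieces of equal measure, and let $Y^l$ be the union of the $l$-th pieces. As $j\to\infty$, the function $\one_{Y^l}-q^{-1}\one_{Y_*}$ tends weakly to $0$ in $L^2(\nu)$. By dominated convergence,
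\[
\int\Big|\int L_{t_0}(x,y)\big(\one_{Y^l}-q^{-1}\one_{Y_*}\big)(y)\,d\nu(y)\Big|\,d\mu(x)\to0
\]
for each of the kernels in Theorem \ref{continuity}(ii). We can therefore fix $j$ so that
\[
\cB(X',Y^l)\ge\frac{\beta}{4q}\mu(X')-\eps_1\quad\text{for all Borel }X'\subset X_*\text{ and }1\le l\le q.
\]

Choose $\eps'$ by \eqref{equi}, with $\eps_1$ in place of $\eps$. Given $t$ and $Y$, take compact sets $Z^l\subset Y^l\cap Y$ with $\nu(Y^l\setminus Z^l)<\eps'$. Let $X^l$ be the relatively open set of points of $X_*$ which are not at distance $t$ from any point of $Z^l$. By \eqref{equi} and \eqref{support},
\[
0=\cB_t(X^l,Z^l)\ge\frac{\beta}{4q}\mu(X^l)-3\eps_1 .
\]
Hence $\mu(X^l)<\eps/q$. The sets $Z^l$ are disjoint, so $X=X_*\setminus\bigcup_lX^l$ has the required property.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mechanism}]
As in \cite{MT}, we work inward from the leaves. Fix $t_0\in I$ and a tree $T$ with $k$ edges, and choose a root. Assign $X_*$ to the vertices of even depth and $Y_*$ to those of odd depth. Let $(t_{ij})_{i\sim j}$ be prescribed edge lengths. We choose a Borel subset $E_i$ of the set assigned to each vertex $i$, so that for every child $j$ of $i$, every point of $E_i$ is at distance $t_{ij}$ from at least $k+1$ points of $E_j$.

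If $i$ has no children, let $E_i$ be the whole assigned set. Otherwise apply Lemma \ref{wiggle} to each child and intersect the resulting sets. By induction toward the root, the measure omitted from each $E_i$ can be made as small as we wish by requiring $\max|t_{ij}-t_0|$ to be small. In particular, the set at the root is non-empty for all $(t_{ij})$ in a neighborhood of $(t_0,\dots,t_0)$. Pick a point in it, and then pick the other points moving away from the root. There are $k+1$ candidates at each step, so the points can be kept distinct.
\end{proof}

\section{Decaying Measures in Various Contexts}\label{sec:contexts}

\subsection{\textit{Proof of Theorem \ref{general}}}

\begin{lem}[Existence of decaying measures]\label{existence}
If $E\subset\R^2$ is compact and $1<s<\dim_{\rm L}(E)$, then $E$ supports an $(s,C_0)$-decaying measure for some $C_0$.
\end{lem}

\begin{proof}
Fix $s'\in(s,\dim_{\rm L}(E))$ and a small $\gamma>0$. Call a dyadic square $Q$ of side $r\le1$ \emph{rich} if it contains a point of $E$ at distance at least $\gamma r$ from $\partial Q$. For $x\in E$, the set $E\cap B(x,r)$ contains $c\gamma^{-s'}$ points which are $\gamma r$-separated. Only $O(\gamma^{-1})$ of these can lie within $\gamma r$ of the grid lines of mesh $r$. So, if $\gamma$ is small enough, every $x\in E$ is within distance $r$ of a rich square of side $r$.

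Let $Q$ be rich with side $r$, and let $x$ be a point witnessing this. The set $E\cap B(x,\gamma r/2)$ contains at least $c_\gamma2^{Ls'}$ points which are $10\cdot2^{-L}r$-separated. For a large fixed $L$, they give at least $2^{Ls}$ distinct rich squares of side $2^{-L}r$ whose closures lie in the interior of $Q$. Start from a rich unit square, iterate, and divide the mass equally at each step. The limit measure is supported on $E$ and is $(s,2^{2Ls})$-decaying.
\end{proof}

The measure in Lemma \ref{existence} has no atoms. It therefore charges two squares of some generation $j$ which are at least $2^{-j}$ apart. Restrict it to these squares, normalize, and dilate by $2^j$. Theorem \ref{mechanism} then applies to $2^jE$, and Theorem \ref{general} follows.

\subsection{\textit{Proof of Theorem \ref{main}}}
The next lemma is a local form of the classical bound $\dim_{\rm H}(K)\ge d(\tau(K))$ from \cite{PT}.

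\begin{lem}[Thickness controls lower dimension]\label{thicklower}
If $\tau(K)\ge\tau>0$, then $\dim_{\rm L}(K)\ge d(\tau)$.
\end{lem}

\begin{proof}
Let $p=1/d(\tau)>1$ and fix $\rho>0$. For $u\le v$ in $K$, let $n$ be the least number of closed intervals of length $\rho$ which cover $K\cap[u,v]$. Say that $[u,v]$ is \emph{guarded} at $u$ if $u$ is the right endpoint of a gap at least as long as every gap inside $[u,v]$, and similarly at $v$. We claim that
\begin{equation}\label{guard}
v-u\le\begin{cases}2\rho n^p&\text{if $[u,v]$ is guarded at both ends,}\\
2(1+1/\tau)\rho n^p&\text{if $[u,v]$ is guarded at $u$.}\end{cases}
\end{equation}
If no gap inside $[u,v]$ is longer than $\rho$, then $v-u\le2\rho n$. Otherwise remove a longest gap $U$. The two remaining intervals have covering numbers $n_1,n_2\ge1$ with $n_1+n_2=n$, and we use induction on $n$.

In the first case both intervals are guarded at both ends and have length at least $\tau|U|$. Thus
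\[
v-u\le2\rho\big(n_1^p+n_2^p+\tau^{-1}\min(n_1,n_2)^p\big)\le2\rho n^p,
\]
because $(1+a)^p-a^p\ge2^p-1=1+1/\tau$ for $a\ge1$. In the second case the left interval is guarded at both ends and has length at least $\tau|U|$, while the right one is guarded at its left end. Hence $v-u\le2(1+1/\tau)\rho(n_1^p+n_2^p)$. This proves \eqref{guard}.

Now let $x\in K$ and $0<r\le\operatorname{diam}K$. Let $U$ be a longest gap meeting $[x-r,x+r]$. By reflection we may assume it lies to the left of $x$. Let $u$ be its right endpoint and let $v=\max(K\cap[x-r,x+r])$, so that $[u,v]$ is guarded at $u$. Either $v\ge x+r/2$, or $v$ is the left endpoint of a gap whose length is between $r/2$ and $|U|$. In both cases $v-u\ge\min(1,\tau)r/2$. By \eqref{guard}, at least $c_\tau(r/\rho)^{d(\tau)}$ intervals of length $\rho$ are needed to cover $K\cap[x-r,x+r]$. Covering numbers are comparable to cardinalities of maximal separated sets, and the lemma follows.
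\end{proof}

Products of separated sets are separated, so $\dim_{\rm L}(K_1\times K_2)\ge d(\tau_1)+d(\tau_2)$. Theorem \ref{main}(i) now follows from Theorem \ref{general}.

For (ii), let $K_i$ be the central Cantor set with contraction ratio $(2+1/\tau_i)^{-1}$. It has thickness $\tau_i$ and box dimension $d(\tau_i)$. If $T$ has $k$ edges, then $\Delta_T(K_1\times K_2)\subset\R^k$ lies in a Lipschitz image of $(K_1\times K_2)^{k+1}$. Its dimension is at most $(k+1)(d(\tau_1)+d(\tau_2))$, which is less than $k$ when $k$ is large.

\section{Continuity of Pruned Distance Measures}\label{sec:continuity}

Fix $\mu,\nu,X_0,Y_0$ as in Theorem \ref{continuity}. From now on, decaying means $(s,C_0)$-decaying. Let $A\ge20$ be an absolute integer constant, to be specified in Lemma \ref{smoothing}, and put
\[
\kappa=\frac{s-1}5,\qquad\theta=\frac{\kappa^{8A}}{10},\qquad\eta=\frac{(s-1)\theta}6,\qquad\alpha=\frac2\eta .
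\]
Implicit constants, and the meaning of ``large'', may depend on these numbers and on $\mu,\nu,C_0$. They never depend on $t$, on a scale, or on an auxiliary function or decaying measure.

We use the convention $\widehat F(\xi)=\int F(z)\exp(-\mathrm i\xi z)\,dz$. Fix even real Schwartz functions $V,\chi$ on $\R$ as follows. The function $\widehat V$ is supported in $[-1,1]$ and equals $1$ on $[-\frac12,\frac12]$. The function $\chi$ is non-negative, is positive on $[-1,1]$, and has integral $1$, and $\widehat\chi$ is supported in $[-\frac12,\frac12]$. Set
\[
V_n=2^nV(2^n\cdot),\quad\chi_n=2^n\chi(2^n\cdot),\quad\psi_n=V_n-V_{n-1},\quad\Lambda_n(v)=2^n(1+2^n|v|)^{-\alpha}.
\]
Then $\widehat{\psi_n}$ is supported where $2^{n-2}\le|\xi|\le2^n$, and $\Lambda_j*\Lambda_n\lesssim\Lambda_j$ for $j\le n$.

For a bounded real Borel function $w$ on $X_0\times Y_0$, let $D(w)$ be the image of $w\,d\mu\,d\nu$ under $(x,y)\mapsto|x-y|$. When $w\ge0$, put
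\[
[w]_n=\sup_t\,2^nD(w)\big([t,t+2^{-n}]\big).
\]
Inside these brackets we identify a set with its indicator. The quantity $[w]_n$ is subadditive and monotone in $w$, and non-decreasing in $n$. Since $\chi_n=\chi_n*V_n$, we have
\begin{equation}\label{norms}
[w]_n\asymp\|V_n*D(w)\|_\infty\asymp\|\Lambda_n*D(w)\|_\infty,
\end{equation}
and the constants in the first comparison are absolute.

\subsection{\textit{Good pairs}}
Let $e(x,y)=(x-y)/|x-y|$ and $e_\ell(x,y)=e(c_\ell(x),c_\ell(y))$. On $X_0\times Y_0$ we have $|e-e_\ell|\le\sqrt2\cdot2^{-\ell}$. For an integer $n\ge 1$, let $\bar n$ be the least power of $2$ with $\bar n\ge n$, and let $\ell_n=\lfloor\frac1{10}\log_2\bar n\rfloor$. Thus $2^{\ell_n}\asymp n^{1/10}$. The letter $N$ always denotes a power of $2$.

\begin{defn}[Heavy points and good pairs]
Let $\si$ be a measure and $e$ a unit vector. A point $p$ is \textbf{$(j,\ell)$-heavy} for $(\si,e)$ if
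\begin{equation}\label{heavy}
\si\{p'\in Q_j(p):|(p'-c_{j+\ell}(p))\cdot e|\le10\cdot2^{-j-\ell}\}>2^{-(1-\eta)\ell}\si(Q_j(p)).
\end{equation}
Let $N\ge 2^{10}$ and $\ell=\ell_N$. A pair $(x,y)\in X_0\times Y_0$ is \textbf{$(\nu,N)$-bad} if $y$ is $(r\ell,\ell)$-heavy for $(\nu,e_\ell(x,y))$ for more than $\eta N/\ell$ of the integers $0\le r<N/\ell$. Let $G^\nu_n$ be the set of pairs which are not $(\nu,N)$-bad for any $N_0\le N\le\bar n$. Define $G_n^\mu$ in the same way, with $x$ and $\mu$ in place of $y$ and $\nu$. Finally, put
\[
G_n=G_n^\mu\cap G_n^\nu,\qquad G=\bigcap_nG_n .
\]
\end{defn}

Here $N_0$ is a large constant, fixed in Lemma \ref{mostgood}. The sets $G_n^\nu$ decrease with $n$ and depend only on $\bar n$. We will often use that
\begin{equation}\label{depends}
\text{membership of $(x,y)$ in $G^\nu_n$ is determined by $Q_{\ell_n}(x)$ and $Q_{4n}(y)$,}
\end{equation}
together with the symmetric facts for $G_n^\mu$.

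The following result is due to Orponen \cite{Orp}; see \cite[Theorem 3.7]{GIOW} for this formulation.

\begin{thm}[Radial projections]\label{radial}
Let $\mu,\nu$ be probability measures on $\R^2$ with disjoint compact supports. Suppose that, for some $s>1$, both give mass $O(r^s)$ to every ball of radius $r$. Then there is $q>1$ such that, for $\nu$-almost every $y$, the image of $\mu$ under $x\mapsto e(x,y)$ has a density $\varphi_y$ on $S^1$, and $\int\|\varphi_y\|_{L^q}^q\,d\nu(y)<\infty$.
\end{thm}

\begin{lem}[Most pairs are good]\label{mostgood}
If $N_0$ is large enough, then $(\mu\times\nu)(G)\ge1/2$.
\end{lem}

\begin{proof}
Fix $j$ and $\ell$. If $y$ is $(j,\ell)$-heavy for $(\nu,e_\ell(x,y))$, then $e(x,y)$ belongs to the set $\Theta(y)$ of directions $e$ for which
\[
\nu\{y'\in Q_j(y):|(y'-y)\cdot e|\le20\cdot2^{-j-\ell}\}>2^{-(1-\eta)\ell}\nu(Q_j(y)).
\]
Since $\nu$ is decaying and $s>1$, the integral of the left side over $e\in S^1$ is
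\[
\lesssim2^{-j-\ell}\int_{Q_j(y)}\frac{d\nu(y')}{|y-y'|}\lesssim2^{-\ell}\nu(Q_j(y)).
\]
So $\Theta(y)$ has length $O(2^{-\eta\ell})$. By Theorem \ref{radial} and H\"older's inequality, the pairs with $e(x,y)\in\Theta(y)$ have measure $O(2^{-c\ell})$, where $c=\eta(1-1/q)$. By Markov's inequality the $(\nu,N)$-bad pairs have measure $O(N^{-c/10})$, and likewise for $\mu$. These bounds are summable over powers of $2$.
\end{proof}

\subsection{\textit{The cancellation estimate}}
Put $J(n)=\lceil2n/3\rceil$. It will be important that the measure $\si$ in the next statement need not be related to $\mu$.

\begin{prop}[Cancellation at a fixed distance]\label{cancel}
Let $n$ be large, let $Q\in\cQ_{J(n)}$ be contained in $X_0$, and let $Y=\{y:Q\times\{y\}\subset G_n^\nu\}$. Let $\si$ be any decaying measure on $Q$, and let $f:Q\to[-1,1]$ be Borel. Then, for every $t\in\R$,
\[
\int_Y\Big|\int\psi_n(t-|x-y|)f(x)\,d\si(x)\Big|\,d\nu(y)\lesssim n^{-A}S,
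\]
where
\[
S=1+\sum_{j=J(n)}^n\int_Y\int\Lambda_j(t-|x-y|)\,d\si(x)\,d\nu(y).
\]
\end{prop}

\begin{proof}
Write $\de=2^{-n}$, $\ell=\ell_n$, and $\la(v)=(1+|v|/(W\de))^{-\alpha}$. The constant $W\ge1$ depends only on $\alpha$ and is chosen in Step 3. We have $\la\asymp\de\Lambda_n$ and
\begin{equation}\label{slow}
\la(v+u)\le\Big(1+\frac{|u|}{W\de}\Big)^{\alpha}\la(v),\qquad\la(v)\lesssim\de^2\ \text{ for }|v|>\de^{1-\eta}.
\end{equation}
On $\Omega=Q\times Y\times\R$ consider the measure
\[
dm=\de^{-2}\la(z-|x-y|)\,\la(z-t)\,d\si(x)\,d\nu(y)\,dz,
\]
whose total mass is $O(S)$. Throughout the proof $v=z-|x-y|$. Under $m$, the conditional law of $x$ given $(y,z)$ and that of $y$ given $(x,v)$ are proportional to
\[
d\si_{y,z}(x')=\la(z-|x'-y|)\,d\si(x')\quad\text{and}\quad
d\nu_{x,v}(y')=\la(v+|x-y'|-t)\one_Y(y')\,d\nu(y'),
\]
respectively. Let
\[
j_r=n-r\ell,\qquad R_i=\lfloor\kappa^in/(3\ell)\rfloor\quad(0\le i\le8A).
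\]
Note that $j_{R_0}\ge J(n)$. We refer to the ranges $R_{i+1}<r\le R_i$ as \emph{blocks}.

\medskip
\noindent\textit{Step 1: Each block contains many branching scales.}
Say that a measure $\zeta$ is \emph{trapped} at $(p,j)$ if
\[
\zeta\big(Q_j(p)\cap B(p,2^{-j-\ell})\big)>\tfrac12\zeta(Q_j(p)).
\]
Call $r$ \emph{branching} for $(x,y,z)$ if $\si_{y,z}$ is not trapped at $(x,j_r)$ and $\nu_{x,v}$ is not trapped at $(y,r\ell)$. We claim that, outside a set of $m$-measure $O(\de^cS)$ for some $c>0$, each block contains at least $2\theta n/\ell$ branching indices.

For a planar set $Z$, let $Z^{(j)}$ be the union of the squares of $\cQ_j$ which meet it. These sets decrease with $j$. If $\zeta$ is trapped at two points of one square of $\cQ_j$, then the two balls intersect. So all such points of that square lie in at most nine squares of $\cQ_{j+\ell}$. Hence, if one measure $\zeta$ is trapped at $(p,j)$ for every $p\in Z$, then
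\begin{equation}\label{trap}
\si(Z^{(j+\ell)})\le9C_02^{-s\ell}\si(Z^{(j)})
\end{equation}
provided $j\ge J(n)$. The same bound holds for $\nu$ whenever $j\ge0$.

We first treat $x$. Fix $(y,z)$, a block with upper end $R=R_i$, and $Q'\in\cQ_{j_R}$. Consider the points $x\in Q'$ for which $\si_{y,z}$ is trapped at $(x,j_r)$ for all but at most $\kappa R$ indices $r$ of the block. Each has at least $(1-2\kappa)R-1$ trapped indices, and there are at most $2^R$ possibilities for the set of these indices. We have $s(1-2\kappa)\ge1+\kappa$. By \eqref{trap}, the points in question have $\si$-measure at most
\[
(18C_0)^R2^{-s\ell((1-2\kappa)R-1)}\si(Q')\le2^{-(1+\kappa/2)R\ell}\si(Q').
\]
Now $\la(z-|x-y|)\lesssim\de2^{R\ell}\Lambda_{j_R}(z-|x-y|)$, and the right side varies by a bounded factor as $x$ ranges over $Q'$. Summing over $Q'$ and integrating in $(y,z)$, we find that the corresponding subset of $\Omega$ has measure $O(2^{-\kappa R\ell/2}S)=O(\de^cS)$.

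We now treat $y$. Fix $(x,v)$ and let $R^*=\lfloor(1-\eta)n/\ell\rfloor>R_0$. Consider the points $y\in Y$ such that $|v+|x-y|-t|\le\de^{1-\eta}$ and $\nu_{x,v}$ is trapped at $(y,r\ell)$ for at least $\theta n/\ell$ indices $0\le r<R^*$. For each such $y$, divide the indices $0\le r<R^*$ into three classes:
\begin{enumerate}[(a)]
\item those for which $\nu_{x,v}$ is trapped at $(y,r\ell)$;
\item among the others, $r=0$ and those for which $y$ is $(r\ell,\ell)$-heavy for $(\nu,e_\ell(x,y))$;
\item the rest.
\end{enumerate}
Since $(x,y)\in G_n^\nu$, class (b) has at most $2\eta n/\ell+1$ elements. Let $Z$ be the set of points $y$ under consideration which give one fixed division.

Suppose $r$ is in class (c) and $y,y''\in Z$ lie in the same square $P\in\cQ_{r\ell}$. Their distances to $x$ differ by at most $2\de^{1-\eta}\le2\cdot2^{-(r+1)\ell}$. On $P$ the vector $e_\ell(x,\cdot)$ is constant and lies within $\sqrt2\cdot2^{-\ell}$ of $e(x,\cdot)$. The mean value theorem gives
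\[
|(y''-y)\cdot e_\ell(x,y)|\le4\cdot2^{-(r+1)\ell}.
\]
Thus $P\cap Z^{((r+1)\ell)}$ lies in the strip attached to $y$ in \eqref{heavy}. As $y$ is not heavy, we obtain $\nu(Z^{((r+1)\ell)})\le2^{-(1-\eta)\ell}\nu(Z^{(r\ell)})$.

For class (a) we use \eqref{trap}. If classes (a) and (b) have $n_a$ and $n_b$ elements, we conclude that $\nu(Z)\le(9C_0)^{R^*}2^{-\gamma}$, where
\begin{align*}
\gamma&=\ell\big(sn_a+(1-\eta)(R^*-n_a-n_b)\big)\\
&\ge(s-1)\theta n+(1-2\eta)n-2\eta n-2\ell=(1+2\eta)n-2\ell .
\end{align*}
There are at most $3^{R^*}$ divisions, and $R^*=o(n)$. So the points $y$ under consideration have total $\nu$-measure at most $\de^{1+\eta}$. By \eqref{slow}, the points with $|v+|x-y|-t|>\de^{1-\eta}$ have $\nu_{x,v}$-measure $O(\de^2)$. In the coordinates $(x,y,v)$ we have $dm=\de^{-2}\la(v)\,d\nu_{x,v}(y)\,d\si(x)\,dv$. Hence, outside a set of $m$-measure $O(\de^\eta)$, fewer than $\theta n/\ell$ indices $r\le R_0$ are trapped on the $y$ side.

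Finally, $\kappa R_i\ge3\theta n/\ell$ for $i<8A$, and the claim follows.

\medskip
\noindent\textit{Step 2: Branching produces non-degenerate quadruples.}
For $1\le r\le R_0$, define a measure $m_r$ on quintuples $(x,x',y,y',z)$ as follows. The triple $(x,y,z)$ is distributed according to $m$. Given this triple, choose $x'$ and $y'$ independently, from the normalized restrictions of $\si_{y,z}$ to $Q_{j_r}(x)$ and of $\nu_{x,v}$ to $Q_{r\ell}(y)$. Put
\[
a=|x-y'|-|x-y|,\qquad a'=|x'-y'|-|x'-y|,\qquad b=a-a'.
\]
We are resampling from conditional laws, so each of $(x',y,z)$ and $(x,y',z+a)$ is again distributed according to $m$. Let $\Gamma_r(x,y,z)$ be the mean of $(b/\de)^2$ over $x'$ and $y'$.

Write $x_u=x+u(x'-x)$ and $y_{u'}=y+u'(y'-y)$. Computing the mixed Hessian of the distance function gives
\begin{equation}\label{hessian}
b=\int_0^1\int_0^1\frac{\big((x'-x)\cdot e(x_u,y_{u'})^\perp\big)\big((y'-y)\cdot e(x_u,y_{u'})^\perp\big)}{|x_u-y_{u'}|}\,du\,du'.
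\end{equation}
In particular $|b|\le|x-x'||y-y'|\le2\de$.

Let $\Omega'\subset\Omega$ be the set where $|v|>\de^{1-\eta}$ or $|z-t|>\de^{1-\eta}$. By \eqref{slow}, $m(\Omega')\lesssim\de$. Discard $\Omega'$ and the exceptional set of Step 1. Also discard the triples for which, for some $r$, one of $(x',y,z)$ and $(x,y',z+a)$ falls in $\Omega'$ with probability greater than $1/4$. By Markov's inequality these last triples have measure $O(n\de)$.

Take a remaining triple and a branching index $R_{8A}<r\le R_0$. With probability at least $1/16$ we have
\[
|x-x'|\ge2^{-j_r-\ell}\ge\de^{1-2\eta},\qquad|y-y'|\ge2^{-(r+1)\ell}\ge\de^{1/2},
\]
while $|x'-y|$ and $|x-y'|$ are both within $2\de^{1-\eta}$ of $|x-y|$. Also $|x-x'|$ and $|y-y'|$ tend to $0$ uniformly as $n\to\infty$. By Taylor's formula, $x'-x$ and $y'-y$ then make angles $o(1)$ with the line spanned by $e(x,y)^\perp$. So \eqref{hessian} gives $|b|\gtrsim|x-x'||y-y'|\ge2^{-2\ell}\de$, and therefore $\Gamma_r\gtrsim2^{-4\ell}\gtrsim n^{-2/5}$.

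Put $h=20A+5$. Since $\ell\lesssim\log n$, we have shown that outside a set of $m$-measure $O(\de^cS)$,
\begin{equation}\label{gammasum}
\sum_{r=R_{i+1}+h}^{R_i}\Gamma_r\ge n^{1/2}\qquad(0\le i<8A).
\end{equation}

\medskip
\noindent\textit{Step 3: Quadruples force a martingale to move.}
For $0\le r\le R_0$ let
\[
M_r(x,y,z)=\frac{\de\int_{Q_{j_r}(x)}\psi_n(z-|x''-y|)f(x'')\,d\si(x'')}{\si_{y,z}(Q_{j_r}(x))}.
\]
This is the conditional expectation, under $m$, of the bounded function $\de\psi_n(v)f(x)/\la(v)$ given $(Q_{j_r}(x),y,z)$. So $M_{R_0},M_{R_0-1},\dots,M_0$ is a martingale, and $|M_r|\lesssim1$. Write $\|\cdot\|$ for the norm of $L^2(m)$. We claim that
\begin{equation}\label{move}
\int\Gamma_rM_r^2\,dm\lesssim\|M_{r-h}-M_r\|^2+2^{-2h\ell}S\qquad(h\le r\le R_0).
\end{equation}

Take a quintuple as in Step 2. If $x''\in Q_{j_{r-h}}(x)$, then by \eqref{hessian} the numbers $z+a-|x''-y'|$ and $z-|x''-y|$ differ by at most $2\de2^{-h\ell}$. The derivatives of $\de\psi_n$ and of $\la$ are $O(\la/\de)$. It follows that
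\[
M_{r-h}(x,y',z+a)=M_{r-h}(x,y,z)+O(2^{-h\ell}).
\]
In the same way, since $z+a=(z+b)+a'$,
\[
M_{r-h}(x',y',z+a)=M_{r-h}(x',y,z+b)+O(2^{-h\ell}).
\]
On the other hand $M_r(x,\cdot,\cdot)=M_r(x',\cdot,\cdot)$. With $\Upsilon=|M_{r-h}-M_r|$, the triangle inequality gives
\begin{multline}\label{loop}
|M_r(x,y,z+b)-M_r(x,y,z)|\le\Upsilon(x,y,z)+\Upsilon(x,y',z+a)\\
+\Upsilon(x',y,z+b)+\Upsilon(x',y',z+a)+O(2^{-h\ell}).
\end{multline}
The first two terms on the right have $L^2(m_r)$ norm $\|\Upsilon\|$.

For the other two, consider the set of quintuples with $x'\in Q_{j_r}(x)$, $y'\in Q_{r\ell}(y)$ and $y,y'\in Y$. On this set, the density of $m_r$ with respect to $\si\times\si\times\nu\times\nu\times dz$ is
\[
\rho=\frac{\la(z-|x-y|)\,\la(z-|x'-y|)\,\la(z-t)\,\la(z+a-t)}{\de^2\,\si_{y,z}(Q_{j_r}(x))\,\nu_{x,z-|x-y|}(Q_{r\ell}(y))}.
\]
The involution $(x,x',y,y',z)\mapsto(x',x,y,y',z+b)$ preserves the set and the product measure. By \eqref{hessian}, it changes each argument of $\la$ by $O(\de)$, once the first two factors are exchanged. This includes the arguments inside the two integrals in the denominator. So it changes $\rho$ by a bounded factor. It carries the first two terms on the right of \eqref{loop} to the next two. Consequently
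\begin{equation}\label{shift}
\int|M_r(x,y,z+b)-M_r(x,y,z)|^2\,dm_r\lesssim\|\Upsilon\|^2+2^{-2h\ell}S.
\end{equation}

Next fix $x,x',y,y'$ with $b\ne0$ and $\int\rho\,dz<\infty$; the latter holds for almost every quadruple. Regard everything as a function of $z$, and write $M_r=M=F/\omega$, where $\omega(z)=\si_{y,z}(Q_{j_r}(x))$. The spectrum of the Schwartz function $F$ lies in $\frac14\le\de|\xi|\le1$. Let $\phi$ be a fixed smooth function which equals $1$ for $\frac14\le|\xi|\le1$ and is supported where $\frac18\le|\xi|\le2$. Then
\[
\frac b\de F=\Xi*\big(F(\cdot+b)-F\big),\qquad\text{where}\quad\widehat\Xi(\xi)=\frac{(b/\de)\,\phi(\de\xi)}{\exp(\mathrm ib\xi)-1}.
\]
On the support of $\widehat\Xi$ we have $|b\xi|\le4<2\pi$. So the functions $\widehat\Xi(\cdot/\de)$ form a bounded family in $C_c^\infty$, and $\int|\Xi(u)|(1+|u|/\de)^{4\alpha}\,du\le C_\alpha$.

By \eqref{slow}, translation by $u$ changes $\rho/\omega^2$ by a factor of at most $(1+|u|/\de)^{8\alpha}$. Also $|\omega(z+b)/\omega(z)-1|\le C_\alpha|b|/(W\de)$. Minkowski's inequality therefore yields
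\begin{align*}
\frac{|b|}\de\|M\|_{L^2(\rho\,dz)}&\le C_\alpha\Big\|\frac{F(\cdot+b)-F}{\omega}\Big\|_{L^2(\rho\,dz)}\\
&\le C'_\alpha\Big(\|M(\cdot+b)-M\|_{L^2(\rho\,dz)}+\frac{|b|}{W\de}\|M\|_{L^2(\rho\,dz)}\Big),
\end{align*}
where $C'_\alpha\ge1$ depends only on $\alpha$. We take $W=2C_\alpha'$ and absorb the last term into the left side. Squaring, integrating in $x,x',y,y'$, and using \eqref{shift}, we obtain \eqref{move}.

\medskip
\noindent\textit{Step 4: Iteration over the blocks.}
Fix $i<8A$, and put
\[
M'=M_{R_i},\qquad M''=M_{R_{i+1}},\qquad M_*=\min_{R_{i+1}\le r\le R_i}|M_r|.
\]
Sum \eqref{move} over $R_{i+1}+h\le r\le R_i$. The terms $\|M_{r-h}-M_r\|^2=\|M_{r-h}\|^2-\|M_r\|^2$ add up to at most $h\|M''\|^2$, and $2^{-2h\ell}\lesssim n^{-4A-1}$. Use \eqref{gammasum}, and the bound $M_*\lesssim1$ on the exceptional set, to get
\[
\|M_*\|^2\lesssim n^{-1/2}\|M''\|^2+n^{-4A}S.
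\]

Now run the martingale from $M'$ toward $M''$, and stop it the first time that $|M_r|\le|M'|/2$. Let $\widetilde M$ be the stopped value. If stopping never occurs, then $\widetilde M=M''$ and $|M'|<2M_*$. By optional stopping,
\[
\|M'\|^2=\int M'\widetilde M\,dm\le\tfrac12\|M'\|^2+2\int M_*|M''|\,dm .
\]
Since $\|M''\|^2\lesssim S$, we conclude that
\[
\|M_{R_i}\|^2\le4\|M_*\|\,\|M''\|\lesssim n^{-1/4}\|M_{R_{i+1}}\|^2+n^{-2A}S.
\]
Combining the $8A$ blocks gives $\|M_{R_0}\|^2\lesssim n^{-2A}S$. By the Cauchy--Schwarz inequality, $\int|M_{R_0}|\,dm\lesssim n^{-A}S$.

To finish, let $\Phi_y(z)=\int\psi_n(z-|x-y|)f(x)\,d\si(x)$. Then $\Phi_y=V_{n+1}*\Phi_y$, so
\[
\int_Y|\Phi_y(t)|\,d\nu(y)\lesssim\de^{-1}\int_Y\int|\Phi_y(z)|\la(z-t)\,dz\,d\nu(y)\le\int|M_{R_0}|\,dm .\qedhere
\]
\end{proof}

\subsection{\textit{Moving between scales}}

\begin{defn}[Admissible weights]
A function $w$ on $X_0\times Y_0$ is \textbf{$n$-admissible} if $w=fg\one_{G^\nu_n}$, where $f,g$ are Borel functions with values in $[-1,1]$ such that
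\begin{itemize}
\item $f(x,y)$ depends on $y$ only through $Q_{\lfloor\log_2n\rfloor}(y)$;
\item $g(x,y)$ depends on $x$ only through $Q_{J(n)}(x)$.
\end{itemize}
We also call $w$ $n$-admissible if it has this form with the roles of $(x,\mu)$ and $(y,\nu)$ exchanged.
\end{defn}

\begin{lem}[Smoothing]\label{smoothing}
For a suitable absolute constant $A$, the following hold for large $n$ and $n_1$.
\begin{enumerate}[(i)]
\item $[G_n^\mu]_n+[G_n^\nu]_n\lesssim n^{A-20}$.
\item If $w$ is $n$-admissible, then $\|\psi_n*D(w)\|_\infty\lesssim n^{-17}$.
\item If $w\ge0$ is $n$-admissible for all $n_1<n\le n_2$, then $[w]_{n_2}\lesssim[w]_{n_1}+n_1^{-16}$.
\end{enumerate}
\end{lem}

\begin{proof}
By symmetry it suffices to treat $G_n^\nu$ and $w=fg\one_{G_n^\nu}$. There are at most $n^2$ different functions $f(\cdot,y)$. Apply Proposition \ref{cancel} to each of them, with $\si$ the normalized restriction of $\mu$ to $Q\in\cQ_{J(n)}$. The factors $g$ and $\one_{G_n^\nu}$ do not depend on $x\in Q$. Multiplying by $\mu(Q)$, summing over $Q$, and using \eqref{norms}, we get
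\begin{equation}\label{raw}
\|\psi_n*D(w)\|_\infty\lesssim n^{3-A}\big(1+[G_n^\nu]_n\big).
\end{equation}
Apply this to $w=\one_{G_N^\nu}$ for $N/2<n\le N$. Since $V_N=V_{N/2}+\sum_{N/2<n\le N}\psi_n$ and $G_N^\nu\subset G_{N/2}^\nu$, it follows from \eqref{norms} that
\[
[G_N^\nu]_N\le C_1[G^\nu_{N/2}]_{N/2}+O(N^{4-A})\big(1+[G_N^\nu]_N\big).
\]
Here $C_1\ge1$ is absolute; in particular it does not depend on $A$. For large $N$ we obtain $1+[G_N^\nu]_N\le2C_1(1+[G^\nu_{N/2}]_{N/2})$, and so $[G_n^\nu]_n\lesssim n^{\log_2(2C_1)}$. We fix $A\ge20+\log_2(2C_1)$, which gives (i). Then (ii) follows from \eqref{raw}, and (iii) follows from (ii) and \eqref{norms} by telescoping.
\end{proof}

\subsection{\textit{The cost of pruning}}
Lemma \ref{mostgood} controls the discarded pairs on average over $t$. We need to control them for each $t$. Let $\pi_e(p)=p\cdot e$, and for a probability measure $\si$ on $[0,1)^2$ put
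\[
u_i(\si,e)=\|\psi_i*\pi_e\si\|_{L^1(\R)}.
\]
Since $\|\psi_i\|_1\lesssim1$ and $\|\psi_i'\|_1\lesssim2^i$, we have
\begin{equation}\label{ulip}
u_i(\si,e)\lesssim1,\qquad|u_i(\si,e)-u_i(\si,e')|\lesssim2^i|e-e'|.
\end{equation}

\begin{lem}[Smooth projections have few heavy points]\label{fewheavy}
Let $\si$ be a probability measure on $[0,1)^2$, and let $e,e'$ be unit vectors with $|e-e'|\le2\cdot2^{-\ell}$. The set $H$ of points which are $(0,\ell)$-heavy for $(\si,e')$ satisfies
\[
\si(H)\lesssim2^{-\eta\ell/2}+\sum_{\eta\ell/2<i\le\ell}u_i(\si,e).
\]
\end{lem}

\begin{proof}
Let $Z$ be the union of the dyadic intervals of length $2^{-\ell}$ which meet $\pi_e(H)$. The $20\cdot2^{-\ell}$-neighborhood of each of them has $\pi_e\si$-measure greater than $2^{-(1-\eta)\ell}$. Hence $Z$ has length $O(2^{-\eta\ell})$. The function $\varphi=\chi_\ell*\one_Z$ satisfies $0\le\varphi\le1$ and $\|\varphi\|_1\lesssim2^{-\eta\ell}$. Also $\varphi\gtrsim1$ on $Z$, and $\varphi=V_\ell*\varphi$. With $i_0=\lfloor\eta\ell/2\rfloor$, we obtain
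\[
\si(H)\lesssim\int\varphi\,d\pi_e\si=\int\varphi\cdot(V_\ell*\pi_e\si)\le\|\varphi\|_1\|V_{i_0}\|_\infty+\sum_{i_0<i\le\ell}u_i(\si,e).\qedhere
\]
\end{proof}

The next lemma says that the directions of good pairs at a fixed distance give smooth projections of any decaying measure. To prove it we place a small copy of that measure at the pin.

\begin{lem}[Projections in the directions of a circle]\label{circleproj}
Let $x\mapsto\si_x$ be a Borel map from $X_0$ to a finite set of decaying measures on $[0,1)^2$, and put $U_i(x,y)=u_i(\si_x,e(x,y))$. Then, for large $i$,
\[
[U_i\one_{G^\nu_{3i}}]_{2i}\lesssim i^{-19}.
\]
\end{lem}

\begin{proof}
Let $Q\in\cQ_{2i}$ be a subsquare of $X_0$ with lower left corner $x_Q$. Let $Y$ be as in Proposition \ref{cancel} for $n=3i$; note that $J(3i)=2i$. Given a decaying measure $\si$ on $[0,1)^2$, let $\tilde\si$ be its image under $p\mapsto x_Q+2^{-2i}p$, and put
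\[
\Phi_y(z)=\int\psi_{3i}(z-|x-y|)\,d\tilde\si(x).
\]
Write $d_y=|x_Q-y|$ and $e=e(x_Q,y)$. Since
\[
|x_Q+2^{-2i}p-y|=d_y+2^{-2i}p\cdot e+O(2^{-4i}),
\]
the function $\Phi_y$ is within $O(2^{-i})$, in $L^1(dz)$, of $2^{2i}(\psi_i*\pi_e\si)(2^{2i}(z-d_y))$. The latter has $L^1$ norm $u_i(\si,e)$, all but $O(2^{-i})$ of which comes from $|z-d_y|\le3\cdot2^{-2i}$. Therefore
\[
\Lambda_{2i}(t-d_y)\,u_i(\si,e)\lesssim\int\Lambda_{2i}(t-z)|\Phi_y(z)|\,dz+2^{-i}\Lambda_{2i}(t-d_y).
\]
Integrate over $y\in Y$, and apply Proposition \ref{cancel} to $\tilde\si$ with $f=1$ at each point $z$. Since $\Lambda_{2i}*\Lambda_j\lesssim\Lambda_{2i}$ for $j\ge2i$, this gives
\[
\int_Y\Lambda_{2i}(t-|x-y|)\,u_i(\si,e(x,y))\,d\nu(y)\lesssim i^{1-A}\Big(1+\int_Y\Lambda_{2i}(t-|x-y|)\,d\nu(y)\Big)
\]
for $x=x_Q$. By \eqref{ulip} the same bound holds for every $x\in Q$. Take $\si=\si_x$ and integrate with respect to $\mu$ over $X_0$. By \eqref{norms} and Lemma \ref{smoothing}(i), we get $[U_i\one_{G^\nu_{3i}}]_{2i}\lesssim i^{1-A}(1+[G^\nu_{3i}]_{3i})\lesssim i^{-19}$.
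\end{proof}

\begin{lem}[Pruning is cheap at every distance]\label{cheap}
For large $N$,
\[
[G_N\setminus G_{2N}]_N\lesssim(\log N)^{-15}.
\]
\end{lem}

\begin{proof}
By symmetry it suffices to treat $G_N\setminus G^\mu_{2N}$. Let $\ell=\ell_{2N}\asymp\log N$. Let $H_r$ be the set of pairs $(x,y)$ for which $x$ is $(r\ell,\ell)$-heavy for $(\mu,e_\ell(x,y))$. Each pair in $G_N\setminus G_{2N}^\mu$ belongs to $H_r$ for at least $\eta N/\ell$ of the indices $10\le r<2N/\ell$. So it is enough to prove that
\[
[H_r\cap G_N]_N\lesssim\ell^{-15}\quad\text{uniformly in }r\ge10 .
\]
We do this by descending to coarser scales twice. Admissibility is used here in its exchanged form, and is checked by means of \eqref{depends}.

The indicator of $H_r\cap G_N$ is bounded by
\[
w=\one_{G^\nu_{3\ell}}\cdot\one_{H_r\cap G_N^\mu}.
\]
Let $2\ell<n\le N$. The first factor depends on $x$ only through its square of generation $\ell_{3\ell}\le\lfloor\log_2n\rfloor$. The second vanishes off $G_n^\mu$, and depends on $y$ only through $Q_\ell(y)$, where $\ell\le J(n)$. Thus $w$ is $n$-admissible, and Lemma \ref{smoothing}(iii) gives
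\begin{equation}\label{descent1}
[w]_N\lesssim[w]_{2\ell}+\ell^{-16}\le[\one_{H_r}w']_{2\ell}+\ell^{-16},\qquad\text{where } w'=\one_{G^\nu_{3\ell}}\one_{G^\mu_{2\ell}}.
\end{equation}

Let $\si_x$ be the normalized restriction of $\mu$ to $Q_{r\ell}(x)$, rescaled to $[0,1)^2$. (On $\mu$-null squares take Lebesgue measure.) Define $U_i$ as in Lemma \ref{circleproj}. Fix $y$, and let $x$ range over one square of $\cQ_{r\ell}$. Since $r\ge10$, both $w'(x,y)$ and $e_\ell(x,y)$ are constant there, and $\Lambda_{2\ell}(t-|x-y|)$ varies by a bounded factor. We may therefore replace $\one_{H_r}$ by its $\mu$-average over the square. Lemma \ref{fewheavy} bounds this average, with $e'=e_\ell(x,y)$ and with $e=e(x,y)$ for any $x$ in the square. Since $[G^\mu_{2\ell}]_{2\ell}\lesssim\ell^A$, the result is
\begin{equation}\label{average}
[\one_{H_r}w']_{2\ell}\lesssim2^{-\eta\ell/2}\ell^A+\sum_{\eta\ell/2<i\le\ell}[U_iw']_{2\ell}.
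\end{equation}

Fix $i$ in this range, so that $i\asymp\ell$, and let $\widetilde U_i(x,y)=U_i(x,c_{J(2i)}(y))$. By \eqref{ulip}, $|\widetilde U_i-U_i|\lesssim2^{-i/3}$. Exchanging $U_i$ and $\widetilde U_i$ in a weight supported on $G^\mu_{2\ell}$ therefore costs $O(2^{-i/3}\ell^A)=O(i^{-16})$ in any bracket $[\,\cdot\,]_n$ with $n\le2\ell$. Consider
\[
w_i=\one_{G^\nu_{3i}}\cdot\big(\widetilde U_i\one_{G^\mu_{2\ell}}\big)\ge\widetilde U_iw'.
\]
For $2i<n\le2\ell$ we have $\ell_{3i}\le\lfloor\log_2n\rfloor$ and $\max(J(2i),\ell_{2\ell})\le J(n)$. So $w_i$ is a bounded multiple of an $n$-admissible weight. Lemmas \ref{smoothing}(iii) and \ref{circleproj} now give
\[
[U_iw']_{2\ell}\lesssim[w_i]_{2\ell}+i^{-16}\lesssim[w_i]_{2i}+i^{-16}\lesssim[U_i\one_{G^\nu_{3i}}]_{2i}+i^{-16}\lesssim i^{-16}.
\]
Inserting this in \eqref{average} and \eqref{descent1} completes the proof.
\end{proof}

\subsection{\textit{Proof of Theorem \ref{continuity}}}
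The bound $(\mu\times\nu)(G)\ge1/2$ is Lemma \ref{mostgood}. Given Borel sets $X\subset X_0$ and $Y\subset Y_0$, consider the continuous functions
\[
p_N=V_N*D(\one_{X\times Y}\one_{G_N}).
\]
We have
\[
p_{2N}-p_N=\sum_{N<n\le2N}\psi_n*D(\one_{X\times Y}\one_{G_{2N}})-V_N*D(\one_{X\times Y}\one_{G_N\setminus G_{2N}}).
\]
For $N<n\le2N$ the weight $\one_{X\times Y}\one_{G_{2N}}$ is $n$-admissible, with $f=\one_X(x)\one_{G^\mu_{2N}}$ and $g=\one_Y(y)$. By Lemma \ref{smoothing}(ii), Lemma \ref{cheap} and \eqref{norms},
\[
\|p_{2N}-p_N\|_\infty\lesssim N^{-16}+(\log N)^{-15}.
\]
This is summable over powers of $2$. Hence $p_N$ converges uniformly, at a rate independent of $X$ and $Y$, to a continuous function $\cB_t(X,Y)$ of $t$.

The measures $D(\one_{X\times Y}\one_{G_N})$ converge in total variation to $D(\one_{X\times Y}\one_G)$, and $V_N$ is an approximate identity. So the limit is the density of $D(\one_{X\times Y}\one_G)$, which proves (i). Part (ii) holds with
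\[
L_t(x,y)=V_N(t-|x-y|)\one_{G_N}(x,y)
\]
for $N$ sufficiently large. \qed

\end{document}
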